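\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ex}[theo]{Example}
\newtheorem{theorem}{Theorem}

\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ddbar}{i\partial\bar{\partial}}
\newcommand{\halmos}{\hfill$\Box$\medskip}
\newcommand{\proof}{\noindent\textbf{Proof.~}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Vanishing of the intrinsic pseudo-volume form\\
for pairs which are not of log-general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the intrinsic pseudo-volume form $\Phi_{X,D}$ of Voisin and Dedieu is identically zero if and only if $K_X+D$ is not big. Here $X$ is any compact connected complex manifold, and $D$ any normal crossing divisor with reduced positive part. This settles Dedieu's logarithmic version of the Kobayashi conjecture, and covers in particular all Calabi-Yau manifolds and all log-$K$-trivial pairs. The required correspondences are obtained by moving the boundary of a holomorphic family of disks. We show that if this construction fails, then $K_X+D$ carries a positively curved singular metric whose curvature is definite almost everywhere.
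\end{abstract}

\section*{Introduction}

The Kobayashi-Eisenman pseudo-volume form $\Psi_X$ of an $n$-dimensional complex manifold $X$ records how large the Jacobian of a holomorphic map from the unit polydisk $\D^n$ to $X$ can be. On a compact curve, it is zero exactly when the genus is at most one. In any dimension it is generically positive on varieties of general type (\cite{KO}), and Kobayashi conjectured that it vanishes generically on all other projective manifolds (\cite{Ko}). This holds for surfaces (see \cite{GG}). In high dimension, Wu and Zhou have recently given counterexamples, which are blow-ups of abelian varieties (\cite{WZ}).

In \cite{Vo}, Voisin enlarges the class of test objects from maps to $K$-correspondences. These are finitely multivalued maps whose Jacobian is holomorphic. The resulting form $\Phi_{X,an}\leq\Psi_X$ is still generically positive on varieties of general type. She proves that it vanishes for three classes of projective manifolds with trivial canonical bundle: those covered by abelian varieties, anticanonical hypersurfaces of rationally connected manifolds, and certain varieties of linear spaces in generic complete intersections.

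Dedieu extends this theory in \cite{De} to pairs $(X,D)$, where $D$ is a normal crossing divisor with reduced positive part. His form $\Phi_{X,D}$, which is $\Phi_{X,an}$ when $D=0$, is recalled in section \ref{s:defs}. His main theorem says that $\Phi_{X,D}=0$ when $X$ is a smooth hypersurface of a smooth rationally connected variety $V$, and $D$ is a reduced normal crossing divisor cut out by a reduced hypersurface $X'$ with $X+X'\in|-K_V|$. He conjectures (\cite[conjecture 4.1]{De}) that $\Phi_{X,D}$ vanishes on a dense Zariski open set for every projective pair such that $K_X+D$ is not big. The proofs in \cite{Vo} and \cite{De} rest on algebraic self-correspondences which dilate the volume, and these come from the special geometry of the examples.

\medskip
In this paper we prove the conjecture, in a stronger form.

\begin{theorem}\label{main}
Let $X$ be a compact connected complex manifold of dimension $n\geq1$, and $D$ be a normal crossing divisor on $X$ with reduced positive part.\\
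\emph{(i)} If $K_X+D$ is not big, then $\Phi_{X,D}$ vanishes at every point of $X$.\\
\emph{(ii)} If $K_X+D$ is big, then $\Phi_{X,D}>0$ outside a proper closed analytic subset.
\end{theorem}

In particular $\Phi_{X,D}=0$ for every log-$K$-trivial pair, with no ambient variety required. Likewise $\Phi_{X,an}=0$ for every Calabi-Yau manifold, projective or not. Part \emph{(ii)} is a routine extension of \cite[theorem 2]{De}, which treats the ample case; it is proved in section \ref{s:big}. Part \emph{(i)} follows from an existence statement. Write $D=D_1-D_2$, with $D_1,D_2$ effective and without common component. Let $\pi:Y\to X\setminus D_1$ be the complement of the zero section in the restriction of the line bundle $K_X(D)$ to $X\setminus D_1$. It carries a tautological holomorphic $n$-form $\Theta$.

\begin{theorem}\label{existence}
Let $(X,D)$ be as in theorem \ref{main}, with $K_X+D$ not big. For every $y_0\in Y$, there exist a connected open set $S\subset\C^n$ containing $0$, a proper holomorphic map $f:S\to\D^n$, and a holomorphic map $G:S\to Y$, such that
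$$f(0)=0,\qquad G(0)=y_0,\qquad G^*\Theta=f^*(dz_1\wedge\dots\wedge dz_n).$$
\end{theorem}

These correspondences avoid $D_1$. Hence $\Phi_{U,an}=0$ also for every smooth quasi-projective variety $U$ which is not of log-general type. The construction is transcendental, and says nothing about the existence of algebraic self-correspondences.

\medskip
Here is the idea of the proof. If $G$ maps a family of disks parametrized by $t\in\D^{n-1}$ to $Y$, then integration along the disks gives a function $Z$ with $G^*\Theta=dZ\wedge dt$. The map $f=(Z,t)$ thus has the right Jacobian, and it only remains to achieve $|Z|>1$ on the boundary of all the disks. This boundary is a union of $(n-1)$-dimensional complex leaves. In section \ref{s:moves} we describe operations which move the leaves, and an open set $W$ of leaves from which finitely many operations suffice. In section \ref{s:curv} we use the leaves which are not in $W$ to define a metric on $K_X(D)$. Either its local weights are identically $-\infty$, which gives theorem \ref{existence}, or they are plurisubharmonic with an almost everywhere definite Hessian. In the second case $K_X+D$ is big, by a theorem of Boucksom and Popovici (\cite{Bo}, \cite{Po}).

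The operations belong to the approximate Riemann-Hilbert method of Forstneri\v{c} and Globevnik (\cite{FG}). Its version for Legendrian disks, in which one coordinate is recovered by integration, is due to Alarc\'on, Forstneri\v{c} and L\'opez (\cite{AFL}). The gluing by sprays follows Drinovec Drnov\v{s}ek and Forstneri\v{c} (\cite{DF}). That iterated disks produce plurisubharmonic envelopes goes back to Poletsky and to Bu and Schachermayer (\cite{Pol}, \cite{BS}), and we test curvature from above as in viscosity theory (\cite{EGZ}). The additional ingredient here is an operation which contracts leaves to points of $X$ at an arbitrarily small cost (lemma \ref{shrink}). Thanks to it, a single point where the curvature degenerates is enough.

\section{Log-$K$-correspondences and families of disks}\label{s:defs}

\subsection{Definitions and first reduction}

We keep the notations of the introduction, and set $L=K_X(D)$ and $X^*=X\setminus(D_1\cup D_2)$. Let $x$ be local coordinates on $X\setminus D_1$, and $h$ be a local equation of $D_2$; we take $h=1$ on $X^*$. We write $(x,q)$, with $q\in\C^*$, for the point of $Y$ which is $q$ times the generator $h\,dx$ of $L$. Then $\Theta=q\,h(x)\,dx$, where $dx=dx_1\wedge\dots\wedge dx_n$.

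Let $\Delta_k=\{z_{n-k+1}\cdots z_n=0\}\subset\D^n$. The Poincar\'e volume form $\kappa_{n,k}$ of $\D^n\setminus\Delta_k$ has density
$$\prod_{j\leq n-k}(1-|z_j|^2)^{-2}\prod_{j>n-k}|z_j|^{-2}(\log|z_j|^2)^{-2}.$$
As a pseudo-metric on the dual of $K_{\D^n}(\Delta_k)$, it is continuous and vanishes along $\Delta_k$.

\begin{defi}[\cite{De}]
A log-$K$-correspondence from $(\D^n,\Delta_k)$ to $(X,D)$ is a reduced closed $n$-dimensional analytic subset $\Sigma\subset\D^n\times X$, proper over $\D^n$, with the following properties. Both projections have generic rank $n$ on each component. The induced maps $f:\widetilde\Sigma\to\D^n$ and $g:\widetilde\Sigma\to X$ from a desingularization have ramification divisors satisfying
\begin{equation}\label{ineq}
R_f-f^*\Delta_k\leq R_g-g^*D.
\end{equation}
It is unramified at $s\in\widetilde\Sigma$ if equality holds near $s$. In that case the Jacobians identify $g^*L$ with $f^*(K_{\D^n}(\Delta_k))$ near $s$, and $f^*\kappa_{n,k}$ defines a pseudo-metric on $L^{-1}_{g(s)}$. The value of $\Phi_{X,D}$ at $x$ is the infimum of these pseudo-metrics, over all $k$, $\Sigma$, and unramified points $s$ with $g(s)=x$.
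\end{defi}

\noindent\textbf{Proof that theorem \ref{existence} implies theorem \ref{main} (i).}
Let $x\notin D_1$, and apply theorem \ref{existence} to a point $y_0$ above $x$. Set $g=\pi\circ G$. The map $f$ is finite, and $g$ has generic rank $n$ since $G^*\Theta\neq0$. So $\Sigma=(f,g)(S)$ is an irreducible $n$-dimensional analytic set, proper over $\D^n$, with both projections of generic rank $n$.

Let $\omega$ be a local generator of $L$, and write $G=q\cdot(\omega\circ g)$. The meromorphic function $\mathrm{pr}_2^*\omega/\mathrm{pr}_1^*dz$ on the normalization $\Sigma^\nu$ pulls back to $1/q$ under the finite surjective map $S\to\Sigma^\nu$. It is thus locally bounded together with its inverse, hence holomorphic and invertible. Therefore (\ref{ineq}) is an equality, with $k=0$. At a point of $\widetilde\Sigma$ above the image of $0\in S$, we get
$$\Phi_{X,D}(\xi)\leq|\langle y_0,\xi\rangle|^2\qquad(\xi\in L_x^{-1}).$$
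As $y_0\in L_x\setminus\{0\}$ is arbitrary, $\Phi_{X,D}$ vanishes at $x$.

Along $D_1$ the vanishing is automatic. Choose a coordinate polydisk centred at the given point, in which $D_2=\sum_{j\leq n-k}l_j\{x_j=0\}$ and $D_1=\Delta_k$, with $k\geq1$. Let $g$ be its inclusion in $X$, and let $f$ raise $x_j$ to the power $l_j+1$ for $j\leq n-k$. This is an unramified log-$K$-correspondence, and $\kappa_{n,k}$ vanishes at the origin.
\halmos

\subsection{Families of disks and their boundaries}

Let $B$ be the closed unit polydisk of $\C^{n-1}$ (a point if $n=1$), with coordinates $t$, and let $dt=dt_1\wedge\dots\wedge dt_{n-1}$. The unit circle $\T$ is parametrized by the angle $\theta$.

\begin{defi}
A leaf is a pair $m=(y,z)$ of maps $y:B\to Y$ and $z:B\to\C$ which extend holomorphically to a neighbourhood of $B$. We give the set of leaves a distance inducing $C^1$ convergence of $y$ and uniform convergence of $z$ on $B$. For $\mu\geq0$, we set $e^\mu m=(e^\mu y,z)$.
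\end{defi}

No condition is imposed on the rank of $y$.

\begin{defi}\label{family}
A family of disks with centre $y_0$ consists of the following data.\\
(i) A function $\gamma$, holomorphic near $\T\times B$, such that for each $t\in B$, $\gamma(\cdot,t)$ embeds $\T$ as a positively oriented smooth Jordan curve around $0\in\C$. We let $\Omega$ be the compact set of those $(w,t)\in\C\times B$ such that $w$ lies on or inside this curve.\\
(ii) A map $G$ to $Y$, holomorphic near $\Omega$, with $G(0,0)=y_0$.
\end{defi}

The fibres of $\Omega\to B$ are simply connected. So there is a unique function $Z$, holomorphic near $\Omega$, such that
$$dZ\wedge dt=G^*\Theta,\qquad Z(0,t)=0.$$
The \emph{boundary} of the family is the continuous loop of leaves
$$m_\theta:\ t\longmapsto(G,Z)\big(\gamma(e^{i\theta},t),t\big).$$
We let $U_{\mathrm{out}}$ be the open set of leaves with $\min_B|z|>1$.

\begin{lem}\label{proper}
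If some family of disks with centre $y_0$ has its boundary in $U_{\mathrm{out}}$, then the conclusion of theorem \ref{existence} holds for $y_0$.
\end{lem}

\proof
The set $\{(w,t)\in\Omega:\ t\in\D^{n-1},\ |Z|<1\}$ does not meet the boundary curves, so it is open in $\C^n$. Since $\Omega$ is compact, $f=(Z,t)$ maps it properly to $\D^n$. Take for $S$ the connected component of the origin.
\halmos

\section{Moving the boundary of a family of disks}\label{s:moves}

In this section we construct an open set $W$ of leaves, such that any boundary contained in $W$ can be moved into $U_{\mathrm{out}}$. All families have the same fixed centre $y_0$.

\subsection{Moves and their gluing}

\begin{defi}
A move consists of a holomorphic map $E(\sigma,t,y)$ from an open subset of $\C\times\C^{n-1}\times Y$ to $Y$ with $E(0,t,y)=y$, and of a function $a\in\{0,t_1/2,\dots,t_{n-1}/2\}$ called its drift. The drift is $0$ unless otherwise stated.
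\end{defi}

Given a leaf $m=(y,z)$, put $F(\sigma,t)=E(\sigma,t,y(t))$ and $F^*\Theta=J\,d\sigma\wedge dt$. For $\sigma\in\C$, put $\hat\sigma(t)=\sigma+|\sigma|a(t)$. If $F$ is defined on all the segments $[0,\hat\sigma(t)]\times\{t\}$, $t\in B$, we define a new leaf
\begin{equation}\label{move}
E_\sigma m:\ t\longmapsto\Big(F(\hat\sigma(t),t),\ z(t)+\int_0^{\hat\sigma(t)}J(s,t)\,ds\Big).
\end{equation}
The map $(\sigma,m)\mapsto E_\sigma m$ is continuous, and its domain is open.

The \emph{rim} of $E$ at $m$ is the set of leaves $E_\sigma m$ with $|\sigma|=1$; when we speak of it, they are all assumed to be defined. A \emph{ray} of $E$ at $m$ is a path $r\in[0,1]\mapsto E_{r\sigma}m$, with $|\sigma|=1$. An \emph{admissible path} is a finite concatenation of rays, possibly of different moves.

\begin{ex}\label{examples}
(i) The trivial move is $E(\sigma,t,y)=y$.\\
(ii) The path $e^\mu m$, $0\leq\mu\leq M$, is a ray of the move $E=e^{M\sigma}y$. Indeed $\pi\circ F$ does not depend on $\sigma$, so $J=0$.\\
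(iii) Let $F=(x_F,q_F)$ be a holomorphic map of $(\sigma,t)$ with values over a coordinate domain, such that $F(0,t)=y(t)$. It comes from the move
$$E(\sigma,t,(x,q))=\big(x+x_F(\sigma,t)-x_F(0,t),\ q\,q_F(\sigma,t)/q_F(0,t)\big),$$
which we call the move defined by $F$. It commutes with the multiplication of $y$ by scalars.
\end{ex}

The next proposition says that moves can be carried out on actual families. Its proof is postponed to paragraph \ref{s:RH}.

\begin{prop}\label{RH}
Let $(m_\theta)$ be the boundary of a family of disks, $I\subsetneq\T$ a closed arc, and $\Lambda\subset\overline{\D}$ a compact set, star-shaped about $0$. Let $E$ be a move such that $E_\sigma m_\theta$ is defined on $I\times\Lambda$, and let $\epsilon>0$. For every large enough integer $N$, the following holds. If $r:\T\to[0,1]$ is any smooth function which vanishes outside $I$ and satisfies $r(\theta)e^{iN\theta}\in\Lambda$, then there is a family of disks whose boundary is uniformly $\epsilon$-close to the loop
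$$\theta\longmapsto E_{r(\theta)e^{iN\theta}}\,m_\theta\quad(\theta\in I),\qquad\theta\longmapsto m_\theta\quad(\theta\notin I).$$
\end{prop}

We shall need different moves on different arcs. Let $U$ be an open set of leaves. We say that a move $E$ \emph{clears} a path $(m^\lambda)_{0\leq\lambda\leq1}$ into $U$ if there is $\lambda_0\in[0,1]$ such that the rim of $E$ at $m^\lambda$ lies in $U$ for $\lambda\leq\lambda_0$, some ray of $E$ at $m^{\lambda_0}$ lies in $U$, and $m^\lambda\in U$ for $\lambda\geq\lambda_0$.

\begin{lem}\label{glue}
Suppose that the boundary of a family of disks is cut into finitely many closed arcs (at least two). Suppose that each arc is equipped with a move whose rim at every leaf of the arc lies in $U$. Suppose finally that from each cut point there starts an admissible path which both adjacent moves clear into $U$. Then some family of disks has its boundary in $U$.
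\end{lem}

\proof
Call a loop of leaves \emph{attainable} if it is a uniform limit of boundaries of families, reparametrized by increasing homeomorphisms of $\T$. Inserting a pause in a loop preserves this property.

We claim that inserting a ray, run forth and back, also preserves it. By continuity, it is enough to treat an actual boundary $(m_\theta)$ and a ray $E_{r\sigma_0}m_{\theta_0}$. Apply proposition \ref{RH} to a short arc $I$ around $\theta_0$ and a thin sector $\Lambda$ around $[0,\sigma_0]$. For large $N$ there is $\theta_1$ in the interior of $I$ with $e^{iN\theta_1}=\sigma_0$. Take for $r$ a bump, rising to $1$ at $\theta_1$ and then decreasing, so narrow that $e^{iN\theta}\in\Lambda$ on its support. When $I$, the angle of $\Lambda$ and $\epsilon$ are small, the resulting boundary is, up to reparametrization, as close as we wish to the desired loop. This proves the claim. By induction, it holds for admissible paths as well.

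Insert the given paths, forth and back, at the cut points, with a pause at each tip. Prolong each arc along the two adjacent paths, up to the relevant parameters $\lambda_0$. We get an attainable loop, disjoint closed arcs $I_j$, and moves $E^j$, such that:
\begin{itemize}
\item[(a)] outside the interiors of the $I_j$, the loop lies in $U$;
\item[(b)] along $I_j$, the rims of $E^j$ lie in $U$;
\item[(c)] at each end of $I_j$, some ray of $E^j$ lies in $U$.
\end{itemize}
These conditions are open, so they are satisfied by an actual boundary $(m_\theta)$.

Write $I_1=[\theta_-,\theta_+]$, and let $\sigma_\pm$ be the directions of the rays in (c). The set of $(\theta,\sigma)\in I_1\times\overline{\D}$ with $E^1_\sigma m_\theta\in U$ contains a compact neighbourhood $O$ of
$$(I_1\times\T)\cup(\{\theta_-\}\times[0,\sigma_-])\cup(\{\theta_+\}\times[0,\sigma_+]).$$
For large $N$, choose $\theta'_\pm$ in the interior of $I_1$, within $4\pi/N$ of $\theta_\pm$, with $e^{iN\theta'_\pm}=\sigma_\pm$. Let $r=1$ on $[\theta'_-,\theta'_+]$, and let $r$ drop to $0$ on two adjacent intervals of length $N^{-2}$. Then $(\theta,r(\theta)e^{iN\theta})\in O$ for all $\theta\in I_1$. Proposition \ref{RH}, with $\epsilon$ small, gives a boundary which satisfies (a), (b), (c) without the arc $I_1$. We remove the other arcs in the same way.
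\halmos

\subsection{Boundaries which can be moved out of the unit disk}

Fix $\epsilon_n\in(0,1)$ such that
\begin{equation}\label{det}
\left|\det\left(\begin{pmatrix}1&0\\ t&\sigma\,\mathrm{Id}_{n-1}\end{pmatrix}+A\right)-\sigma^{n-1}\right|\leq\frac1{2n}
\end{equation}
for $t\in B$, $|\sigma|\leq1$, and every matrix $A$ with entries of modulus at most $\epsilon_n$. By a \emph{chart} we mean a biholomorphism $x$ from an open subset of $X^*$ onto the polydisk of radius $2$. A leaf is \emph{small} in this chart if $y(t)=(x(t),q(t))$, where the components of $x(t)$ and their first derivatives have modulus less than $\epsilon_n$ on $B$. We consider the open sets of leaves
\begin{align*}
V_x&=\big\{m\text{ small in the chart }x,\ \ \min\nolimits_B|q|>8n(1+\max\nolimits_B|z|)\big\},\\
V_\infty&=\big\{m:\ \re(\bar\alpha z)>1\text{ on }B\text{ for some }\alpha\in\T\big\},
\end{align*}
and we let $U_0$ be the union of $V_\infty$ and of all the $V_x$.

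\begin{lem}\label{closing}
If a family of disks has its boundary in $U_0$, then another one has its boundary in $U_{\mathrm{out}}$.
\end{lem}

\proof
Cut the boundary into arcs, each contained in $V_\infty$ or in some $V_x$. On the former we use the trivial move, and on the latter the move
$$E^x:(x,q)\longmapsto(x+\sigma\cdot(1,t),\,q).$$
By (\ref{det}), for a small leaf and $|\sigma|\leq1$, this move adds to $z$ the function $q(t)(\sigma^n/n+\beta(\sigma,t))$, where $|\beta|\leq1/(2n)$. Moreover $\beta=0$ if $x(t)$ is constant. In particular, its rim lies in $U_{\mathrm{out}}$ as soon as
\begin{equation}\label{big-q}
\min|q|>2n(1+\max|z|).
\end{equation}

It remains to find the paths required by lemma \ref{glue}. Let $m=(y,z)$ be the leaf at a cut point. If both adjacent arcs are of type $V_\infty$, the constant path will do. Otherwise we work in the chart $x$ of an adjacent arc. Choose $\alpha$ as in the definition of $V_\infty$ if $m\in V_\infty$, and $\alpha=1$ if not. Put $A=\max|z|$.

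We first follow the ray defined by $F(\sigma,t)=y((1-\sigma)t)$, $0\leq\sigma\leq1$. Since $F$ factors through $\C^{n-1}$, we have $F^*\Theta=0$, and we arrive at $(y(0),z)$. Write $y(0)=(x^0,q^0)$. We then follow the ray defined by
$$F(\sigma,t)=\big(x^0+\delta\sin\vartheta\cdot(1,t),\ q^0(1+b\sin^{n+1}\vartheta\cos\vartheta)\big),\qquad\vartheta=2\pi N\sigma,$$
with $N$ an integer. It adds to $z$ the constant
$$q^0\delta^n\Big(\frac{\sin^n\vartheta}{n}+b\int_0^\vartheta\sin^{2n}u\,\cos^2u\,du\Big).$$
Choose $b\in\C$ so that this equals $(2+A)\alpha$ at $\sigma=1$. For fixed $\delta$ we have $b=O(1/N)$. Taking $\delta$ small and then $N$ large, the ray stays as close as we wish to the segment $(y(0),z+s\alpha)$, $0\leq s\leq2+A$, and has the same endpoint.

If $m\in V_\infty$, the whole path lies in $V_\infty$, so the trivial move clears it. Now consider the chart of either adjacent arc. Along the path, the leaves remain small in this chart, with $\min|q|>8n(1+A)$ and $\max|z|<3+2A$. So (\ref{big-q}) holds. At the endpoint $y$ is constant and $\re(\bar\alpha z)\geq2$. Hence the ray of $E^x$ in a direction $\sigma$ with $\bar\alpha q\sigma^n>0$ lies in $V_\infty$. Thus both adjacent moves clear the path into $U_{\mathrm{out}}$.
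\halmos

Call an open set $U$ of leaves \emph{stable} if $e^\mu U\subset U$ for all $\mu\geq0$. The set $U_0$ is stable.

\begin{defi}\label{plus}
For a stable open set $U$, let $U^+$ be the set of leaves $m$ for which there exist a move $E$ and a number $M\geq0$ with the following two properties: the rim of $E$ at $e^\mu m$ lies in $U$ for $0\leq\mu\leq M$, and some ray of $E$ at $e^Mm$ lies in $U$.
\end{defi}

The same pair $(E,M)$ works for all leaves near $m$, so $U^+$ is open. It contains $U$, by the trivial move. It is stable: for $\mu\leq M$ the pair $(E,M-\mu)$ works for $e^\mu m$, and for $\mu\geq M$ we have $e^\mu m\in U$. We may thus define
$$U_{j+1}=U_j^+,\qquad W=\bigcup\nolimits_{j\geq0}U_j.$$

\begin{prop}\label{W}
The set $W$ is open and stable, and $W^+=W$. If a family of disks with centre $y_0$ has its boundary in $W$, then the conclusion of theorem \ref{existence} holds for $y_0$.
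\end{prop}

\proof
A compact subset of $W$ lies in some $U_j$. This gives $W^+=W$, and shows that the given boundary lies in some $U_{j+1}$. Cut it into arcs, on each of which a single pair $(E,M)$ of definition \ref{plus} works. At a cut point $m$, take the path $e^\mu m$, $0\leq\mu\leq M'$, where $M'$ is the larger of the two adjacent numbers $M$. Since $U_j$ is stable, both adjacent moves clear it into $U_j$. By lemma \ref{glue}, some family has its boundary in $U_j$. We descend to $U_0$ by induction, and conclude by lemmas \ref{closing} and \ref{proper}.
\halmos

\subsection{Realization of a move}\label{s:RH}

\noindent\textbf{Proof of proposition \ref{RH}.}
Choose open polydisks $B\subset B''\Subset B'$, and arcs $I\Subset I''\Subset I'$, with $B'$ and the open arc $I'$ close to $B$ and $I$. We may assume $|a|\leq2/3$ on $B'$. The map $(\zeta,t)\mapsto(\gamma(\zeta,t),t)$ is biholomorphic near $\T\times\overline{B'}$, and we use $(\zeta,t)$ as coordinates there. For $\varrho$ close to $1$, let $\Omega(\varrho)\subset\C\times B'$ be the open set enclosed by the curves $|\zeta|=\varrho$. It is pseudoconvex and contractible.

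Take $\varrho>1$ close to $1$. The graph of $G$ over $\Omega(\varrho)$ has a Stein neighbourhood (\cite{Siu}), hence a holomorphic tubular neighbourhood compatible with the projection to $\Omega(\varrho)$. Its normal bundle $G^*T_Y$ is trivial by the Oka-Grauert principle (see \cite[chapters 3 and 5]{Fo}). After shrinking, we thus have a holomorphic map $\mathcal G(u,\xi)$ to $Y$, for $u$ near $\overline{\Omega(\varrho)}$ and $\xi$ in a ball of $\C^{n+1}$, such that $\mathcal G(u,0)=G(u)$ and each $\mathcal G(u,\cdot)$ is an open embedding. Put
$$\mathcal F(\zeta,\sigma,t,\xi)=E(\sigma,t,\mathcal G(\zeta,t,\xi)),\qquad F(\zeta,\sigma,t)=\mathcal F(\zeta,\sigma,t,0).$$
Let $\Lambda_t$ be the $\eta_0$-neighbourhood of $\{\hat\sigma(t):\sigma\in\Lambda\}$. It is star-shaped about $0$. If $\eta_0$ is small and $I',B'$ are close enough to $I,B$, then $\mathcal F$ is holomorphic near the closure of the set
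$$\big||\zeta|-1\big|<4\eta_0,\quad\arg\zeta\in I',\quad t\in B',\quad\sigma\in\Lambda_t,\quad|\xi|<\eta_0.$$
For small $\sigma$ and $\xi$ we can write
$$\mathcal F(\zeta,\sigma,t,\xi)=\mathcal G\big(\zeta,t,\xi+b(\zeta,\sigma,t,\xi)\big),$$
where $b$ is holomorphic and vanishes for $\sigma=0$. All these data are now fixed. We let $\eta<\eta_0$ be a small positive number, to be chosen at the end.

\medskip\noindent\emph{Step 1: a linear splitting.} Consider the open sets over $B'$
\begin{align*}
A_0&=\Omega(1-2\eta)\cup\{1-4\eta<|\zeta|<1-\eta,\ \arg\zeta\in I'\},\\
A_1&=\{1-2\eta<|\zeta|<1+\eta,\ \arg\zeta\in I'\}.
\end{align*}
We claim that every bounded holomorphic function $\varphi$ on $A_0\cap A_1$ can be written $\varphi_0-\varphi_1$, where $\varphi_i$ is holomorphic on $A_i$, $\varphi_0$ vanishes at $(w,t)=(0,0)$, and $\varphi\mapsto\varphi_i$ is linear and bounded for the sup norms.

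Let $\chi$ be a smooth function of $|\zeta|$, equal to $0$ near $1-2\eta$ and to $1$ near $1-\eta$. Consider the Cauchy transform of $\varphi\,\bar\partial\chi$ in the variable $w$,
$$u(w,t)=\frac1{2\pi i}\iint\frac{\varphi(\zeta,t)\,\partial_{\bar\zeta}\chi\;\partial_\zeta\gamma(\zeta,t)}{\gamma(\zeta,t)-w}\,d\zeta\wedge d\bar\zeta,$$
the integral being taken over $1-2\eta<|\zeta|<1-\eta$, $\arg\zeta\in I'$. It is bounded by a constant times $\sup|\varphi|$. The functions $\varphi_0=\chi\varphi-u$ and $\varphi_1=(\chi-1)\varphi-u$, with the products extended by zero, are holomorphic in $w$. They are holomorphic in $(w,t)$ away from the support of $d\chi$. The fibres of $A_i\to B'$ are connected, so Taylor expansion in $w$ and the Cauchy estimates propagate joint holomorphy to all of $A_i$. Subtracting $\varphi_0(0,0)$ from both functions proves the claim.

\medskip\noindent\emph{Step 2: the new map.} On $A_0\cap A_1$ we have $|\zeta^N|\leq\delta_N:=(1-\eta)^N$. For large $N$, the map $\varphi\mapsto b(\zeta,\zeta^N,t,\varphi_1)$ is therefore a contraction of a small fixed ball in the space of bounded holomorphic maps $A_0\cap A_1\to\C^{n+1}$. Its fixed point is $O(\delta_N)$ and satisfies $\varphi_0=\varphi_1+b(\zeta,\zeta^N,t,\varphi_1)$. Hence the formulas
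$$G'=\mathcal G(\cdot,\varphi_0)\ \text{ on }A_0,\qquad G'=\mathcal F(\zeta,\zeta^N,t,\varphi_1)\ \text{ on }A_1\cap\{\zeta^N\in\Lambda_t\}$$
define one holomorphic map, and $G'(0,0)=y_0$.

\medskip\noindent\emph{Step 3: the new curves.} Using principal roots, put
$$\zeta(\theta,t)=\big(r(\theta)+(1-3\eta)^N\big)^{1/N}\,e^{i\theta}\,\big(1+a(t)e^{-iN\theta}\big)^{1/N}.$$
We have $\partial_\theta\arg\zeta=\re\big((1+ae^{-iN\theta})^{-1}\big)>0$. So for each $t$ this is an embedded curve, star-shaped about $0$ in the $\zeta$-plane.

In what follows, $o(1)$ refers to $N\to\infty$ with $\eta$ fixed, and the constants in $O(\eta)$ do not depend on $\eta$ or $N$. All estimates are uniform in $r$, $\theta$ and $t\in B''$. With $\sigma=r(\theta)e^{iN\theta}$, we have
\begin{equation}\label{curve}
\zeta(\theta,t)=e^{i\theta}+O(\eta)+o(1),\qquad\zeta(\theta,t)^N=\hat\sigma(t)+o(1).
\end{equation}
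For large $N$ we have $1-4\eta<|\zeta|<1+\eta/2$ on the curve. Moreover $|\zeta|<1-5\eta/2$ if $\theta\notin I$, and $\arg\zeta\in I''$ if $\theta\in I$. As $\Lambda_t$ is star-shaped, $G'$ is defined near the region $\Omega'$ enclosed by the curves $\gamma(\zeta(\theta,t),t)$. Let $Z'$ be the corresponding primitive.

\medskip\noindent\emph{Step 4: the new boundary.} Cut $\Omega'$ along $|\zeta|=1-3\eta/2$. Over $B''$, the inner and outer parts lie in compact subsets of $A_0$ and $A_1$ respectively, which do not depend on $N$ or $r$. On these, the $\varphi_i$ and their derivatives are $O(\delta_N)$. On the inner part, $(G',Z')$ is therefore within $o(1)$ of $(G,Z)$. On the outer part, $G'$ is within $o(1)$ of $F_N:=F(\zeta,\zeta^N,t)$, and $G'^*\Theta=F_N^*\Theta+O(N\delta_N)$.

Write $F^*\Theta=(J_1\,d\zeta+J_2\,d\sigma)\wedge dt$ modulo multiples of $d\zeta\wedge d\sigma$. These multiples vanish on $\sigma=\zeta^N$. Put $\Pi(\zeta,\sigma,t)=\int_0^\sigma J_2(\zeta,s,t)\,ds$. On the outer part,
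$$\frac{\partial}{\partial\zeta}\Big(Z'-\Pi(\zeta,\zeta^N,t)\Big)=(J_1-\partial_\zeta\Pi)(\zeta,\zeta^N,t)+o(1),$$
and $J_1-\partial_\zeta\Pi$ is bounded independently of $\eta$ and $N$. We integrate along a radius from $|\zeta|=1-3\eta/2$, where $\zeta^N=o(1)$, and get
$$Z'=Z(\zeta,t)+\Pi(\zeta,\zeta^N,t)+O(\eta)+o(1).$$
At a point of the new curve which lies in the inner part, we have $r(\theta)=o(1)$ by (\ref{curve}). Comparing with (\ref{move}) and (\ref{curve}), we see in both cases that the new boundary leaves are within $O(\eta)+o(1)$ of the required ones, uniformly on $B''$. By the Cauchy estimates, the same holds in $C^1$ on $B$. We choose $\eta$ small, then $N$ large.

Finally, we replace the smooth function $\theta\mapsto\gamma(\zeta(\theta,t),t)$ by a long partial sum of its Fourier series. This is holomorphic near $\T\times B$. It is arbitrarily $C^1$-close to the original, uniformly for $t$ near $B$, so it satisfies definition \ref{family} and changes the boundary leaves arbitrarily little.
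\halmos

\section{An extremal metric on the log-canonical bundle}\label{s:curv}

This section contains the proof of theorem \ref{existence}. We attach a metric on $L$ to the complement of $W$, and study its curvature.

\subsection{Definition and upper bounds}

Let $\omega$ be a local generator of $L$. A \emph{point leaf} over $x\in X\setminus D_1$ is a leaf of the form
$$t\longmapsto\big(q\,e^{c\cdot t}\,\omega(x),\ z\big),\qquad q\in\C^*,\ c\in\C^{n-1},\ z\in\C,$$
where $c\cdot t=\sum c_jt_j$. With $|\cdot|$ the Euclidean norm and $\sup\emptyset=-\infty$, we set for $x\in X^*$
\begin{equation}\label{defv}
v_\omega(x)=\sup\big\{\log|q|^2-|c|^2+|z|^2\ :\ (qe^{c\cdot t}\omega(x),z)\notin W\big\}.
\end{equation}
For a unit $u$ we have $v_{u\omega}=v_\omega-\log|u|^2$. So the $v_\omega$ transform as the weights of a metric $\|\omega\|^2=e^{-v_\omega}$ on $L$. We often omit the index $\omega$.

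\begin{lem}\label{bound}
The function $v_\omega$ is bounded above near every point of $X\setminus(D_1\cap D_2)$ at which $\omega$ generates $L$. It is upper semi-continuous on $X^*$, and the supremum in (\ref{defv}) is attained when it is finite.
\end{lem}

\proof
Let $o\in X\setminus(D_1\cap D_2)$. We first show that there is a constant $C$ such that a point leaf over a point of $X^*$ near $o$ lies in $W$ as soon as $\min_B|qe^{c\cdot t}|>C$. The choice of $\omega$ is irrelevant for this.

Suppose $o\notin D_2$. Take coordinates $w$ centred at $o$, on a unit polydisk which misses $D_2$ and in which $D_1=\{w_1\cdots w_k=0\}$, with $k\geq0$. For $w^0\in X^*$ near $o$, the map
$$x\longmapsto\big(w^0_1e^{x_1/4},\dots,w^0_ke^{x_k/4},\,w^0_{k+1}+x_{k+1}/4,\dots,w^0_n+x_n/4\big)$$
is the inverse of a chart, in which $\omega=dw/(w_1\cdots w_k)$ equals $4^{-n}dx$. Take $C=16n\,4^n$. Then the leaf lies in $V_x$ if $|z|\leq1$, and in $V_\infty$ if $|z|>1$. So in this case it even lies in $U_0$.

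Suppose $o\in D_2\setminus D_1$. Take coordinates $w$ centred at $o$, on an open subset of $X\setminus D_1$ containing the disk $\{(\sigma,0):|\sigma|\leq1\}$, and such that the boundary of this disk misses $D_2$. Consider the move $(w,q)\mapsto(w+(\sigma,0),q)$. It takes point leaves to point leaves: $z$ is unchanged if $n\geq2$, and all leaves are point leaves if $n=1$. For $w^0\in X^*$ near $o$, the rim lies over a fixed compact subset of $X^*$. By the first case, if $C$ is large, the rim at $e^\mu m$ lies in $U_0$ for all $\mu\geq0$. The disk through $w^0$ meets $D_2$ in finitely many points, so one of its radii lies in $X^*$. By the first case again, the corresponding ray at $e^Mm$ lies in $U_0$ for large $M$. Hence $m\in U_0^+$.

It follows that the point leaves near $o$ which occur in (\ref{defv}) satisfy
$$|z|\leq1,\qquad\log|q|\leq\log C+\sum|c_j|.$$
This gives $v_\omega\leq2\log C+n$. It also shows that $(q,c,z)$ stays in a compact subset of $\C^*\times\C^{n-1}\times\C$ as long as the quantity in (\ref{defv}) is bounded below. Since $W$ is open, the remaining assertions follow.
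\halmos

\subsection{Strict positivity of the curvature}

The main point of the proof is the following.

\begin{prop}\label{key}
Let $x$ be holomorphic coordinates centred at a point of $X^*$ where $v$ is finite. Let $P$ be a real polynomial of degree at most $2$ such that $P(0)=v(0)$ and $v(x)\leq P(x)+o(|x|^2)$. Then $\ddbar P$ is positive definite.
\end{prop}

We argue by contradiction, and first normalize the situation. After a unitary change of coordinates, $P=2\re H+\sum\lambda_j|x_j|^2$, with $H$ holomorphic and $\lambda_1\leq0$. Write $x=(x_1,x')$. By separating the cases $|x_1|\leq|x'|$ and $|x_1|\geq|x'|$, we bound the term $o(|x|^2)$ near $0$ by $|x'|^2+o(|x_1|^2)$. We then dilate the coordinates. We take $\omega=dx$, which only modifies the holomorphic function $H$. We may thus assume that $x$ is a chart on which
\begin{equation}\label{slab}
v(x)\leq2\re H(x)+|x'|^2+\psi(|x_1|),\qquad v(0)=2\re H(0),
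\end{equation}
where $\psi\geq0$ is non-decreasing and $\psi(s)=o(s^2)$.

Put $R=\epsilon_n/2$. Let $k$ be a holomorphic function near $B$ which is bounded by $R$ on $B$, together with its first derivatives. Write $\|k\|=\max_B|k|$. An \emph{affine leaf on the graph of $k$} is a leaf with $z$ constant and
\begin{equation}\label{affine}
x'_j(t)=p_j+\beta_jt_j,\qquad x_1(t)=k(x'(t)),\qquad q(t)=e^{H(x(t))+\ell+c\cdot t},
\end{equation}
where the complex constants satisfy $|p_j|+3|\beta_j|\leq R$ for $1\leq j\leq n-1$. Such a leaf is small. We attach to it
$$Q(t)=2\re(\ell+c\cdot t)+|t|^2-|x'(t)|^2,\qquad\rho(m)=|z|^2+\min_{t\in\C^{n-1}}Q(t).$$
If $\tau$ is the point where the minimum is attained, then
\begin{equation}\label{square}
Q(t)=Q(\tau)+\sum\nolimits_j(1-|\beta_j|^2)\,|t_j-\tau_j|^2.
\end{equation}

We shall use the following observation twice. Let $m$ be an affine leaf, and $E$ the move defined by a map $F$, with any drift. Assume that $\pi\circ F$ takes its values in the graph of $k$, and that the $y$-components of the $E_\sigma m$, $|\sigma|\leq1$, are those of affine leaves. Since the graph has dimension $n-1$, we have $F^*\Theta=0$. So $z$ is unchanged, and $E_\sigma(e^\mu m)=e^\mu E_\sigma m$. For large $M$, all the leaves $e^ME_\sigma m$ lie in $V_x$. As $W$ is stable and $W^+=W$, we conclude that
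\begin{equation}\label{obs}
m\notin W\quad\Longrightarrow\quad E_\sigma m\notin W\ \text{ for some }\sigma\in\T.
\end{equation}

\begin{lem}\label{shrink}
If an affine leaf $m$ on the graph of $k$ is not in $W$, then $\rho(m)\leq\psi(\|k\|)$.
\end{lem}

\proof
If all $\beta_j$ vanish, then $m$ is a point leaf over $(k(p),p)$, and
$$\rho(m)=|z|^2+2\re\ell-|c|^2-|p|^2.$$
The inequality then follows from (\ref{defv}) and (\ref{slab}). In general, we shall reduce the $\beta_j$ to zero one after the other, staying outside $W$ and losing arbitrarily little on $\rho$.

Fix $j$ and a large integer $N$, and put $b=\beta_j/N$. We perform the following step $N$ times, with this fixed $b$. Let $\tau$ be the minimum point of the current leaf. Define $F(\sigma,t)$ by (\ref{affine}), with
$$p_j\ \text{ replaced by }\ p_j-2b\sigma,\qquad\ell\ \text{ replaced by }\ \ell-2b\sigma\,\overline{x'_j(\tau)}.$$
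Consider the move defined by $F$, \emph{with drift} $a=t_j/2$. The leaf $E_\sigma m$ is affine, with $p_j-2b\sigma$ and $\beta_j-|\sigma|b$ in place of $p_j$ and $\beta_j$; note that $|p_j|+3|\beta_j|$ does not increase. By (\ref{obs}) there is $\sigma\in\T$ with $E_\sigma m\notin W$. This is our next leaf. After $N$ steps, $\beta_j=0$.

Let us estimate the loss in one step. Put $d(t)=-b(2\sigma+t_j)$ and $s=t_j-\tau_j$. The step adds to $Q$ the function
$$2\re\big(d\,\overline{x'_j(\tau)}\big)-|x'_j(t)+d|^2+|x'_j(t)|^2=|\beta_js|^2-|\beta_js+d|^2.$$
So the $j$-th term of the sum in (\ref{square}) is replaced by
$$|s|^2-|\beta's+d(\tau)|^2,\qquad\beta'=\beta_j-b.$$
This has minimum $-|d(\tau)|^2/(1-|\beta'|^2)$, attained at $s=\overline{\beta'}\,d(\tau)/(1-|\beta'|^2)$. As $|\beta'|\leq1/2$, the number $\rho$ decreases by at most $2|d(\tau)|^2$, and $\tau_j$ moves by at most $|d(\tau)|\leq|b|(2+|\tau_j|)$. Over the $N$ steps, $2+|\tau_j|$ is therefore multiplied by at most $(1+|b|)^N\leq e$. So each step costs $O(1/N^2)$, and the total loss is $O(1/N)$.
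\halmos

\noindent\textbf{Proof of proposition \ref{key}.}
By lemma \ref{bound}, there is a point leaf $m_0\notin W$ over $0$ which realizes $v(0)$. Write it in the form (\ref{affine}), with $k=0$, $p=\beta=0$ and $z=z_0$. Then $|z_0|\leq1$, $\rho(m_0)=0$, and $\tau=-\bar c$.

We first spread this leaf along the hyperplane $x_1=0$; if $n=1$ there is nothing to do. Choose $\beta_0>0$ with $\beta_0(3+|\tau|)\leq R$, and use the move defined by
$$x_1=0,\qquad x'=\sigma\beta_0(t-\tau),\qquad q=e^{H(x)+\ell+c\cdot t}.$$
By (\ref{obs}), we get an affine leaf $m_1\notin W$ with $x'(t)=\beta(t-\tau)$, for some $\beta\in\C^*$. Its function $Q$ differs from that of $m_0$ by $-|\beta|^2|t-\tau|^2$, so $\rho(m_1)=0$.

We now move in the direction $x_1$. For $|s|$ small and $x'$ near $B$, let $k_s(x')$ be the holomorphic solution of the differential equation
$$\frac{\partial k_s}{\partial s}=\beta^{1-n}\exp\Big(\bar z_0s-H(k_s,x')-\ell-c\cdot(\tau+x'/\beta)\Big),\qquad k_0=0.$$
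The function $k_s$ and its first derivatives in $x'$ are $O(|s|)$ on $B$. For small $\delta\in(0,1/4]$, let $E$ be the move defined by the map $F$ given by
$$x'=\beta(t-\tau),\qquad x_1=k_{\delta\sigma}(x'),\qquad q=e^{H(x)+\ell+c\cdot t-\bar z_0\delta\sigma}.$$
The differential equation says exactly that $F^*\Theta=\delta\,d\sigma\wedge dt$. Hence $E_\sigma(e^\mu m_1)$ is an affine leaf on the graph of $k_{\delta\sigma}$. It has $z=z_0+e^\mu\delta\sigma$, and $\ell$ is replaced by $\ell+\mu-\bar z_0\delta\sigma$. For $|\sigma|\leq1$ and $0\leq\mu\leq1$, we find
$$\rho\big(E_\sigma(e^\mu m_1)\big)=2\mu+2(e^\mu-1)\re(\bar z_0\delta\sigma)+e^{2\mu}\delta^2|\sigma|^2\ \geq\ \mu+\delta^2|\sigma|^2.$$
On the other hand $\psi(\|k_{\delta\sigma}\|)=o(\delta^2)$, uniformly in $\sigma$. If $\delta$ is small, lemma \ref{shrink} shows that this leaf lies in $W$ whenever $|\sigma|=1$ or $\mu=1$. Thus $m_1\in W^+=W$, a contradiction.
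\halmos

\subsection{Existence of the correspondences}

We use two known results. The first one is \cite[theorem 3.4]{ABC}, applied to the gradient of a Newtonian potential.

\begin{theo}[Alberti-Bianchini-Crippa]\label{ABC}
The gradient of a locally integrable subharmonic function is $L^1$-differentiable almost everywhere. That is, for almost every point there is an affine map $A$ such that the mean of $|\nabla v-A|$ on the ball of radius $r$ about this point is $o(r)$.
\end{theo}

The second one is \cite[theorem 1.3]{Po}. For K\"ahler manifolds it is \cite[theorem 1.2]{Bo}.

\begin{theo}[Boucksom, Popovici]\label{BP}
Let $L$ be a line bundle on a compact complex manifold $X$ of dimension $n$. Suppose that $L$ has a singular metric with curvature current $T\geq0$, whose absolutely continuous part satisfies $\int_XT_{ac}^n>0$. Then $L$ is big.
\end{theo}

\begin{prop}\label{dichotomy}
If $v$ is not identically $-\infty$ on $X^*$, then $L$ is big.
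\end{prop}

\proof
We first check that $v$ is plurisubharmonic. Suppose that on some coordinate ball a harmonic function $u$ dominates $v$ on the boundary, but not inside. For small $\epsilon>0$, the function $v-u+\epsilon|x|^2$ then has an interior maximum. At that point $v$ is touched from above by a smooth function with negative Laplacian, contrary to proposition \ref{key}. So $v$ is subharmonic in every system of holomorphic coordinates, hence plurisubharmonic. It is locally integrable because $X^*$ is connected.

By lemma \ref{bound}, the weights $v_\omega$ extend as plurisubharmonic functions to $X\setminus(D_1\cap D_2)$. They extend across $D_1\cap D_2$ too, since this set has codimension at least $2$ (\cite{GR}). We obtain a singular metric on $L$ with curvature $T=\ddbar v\geq0$.

Consider a point of $X^*$, taken as origin, where $v$ is finite, where theorem \ref{ABC} applies, and where Lebesgue's differentiation theorem holds for the coefficients of $T$. Almost every point is of this kind. The linear part of $A$ is an $L^1_{loc}$ limit of rescaled gradients, so it is symmetric. Hence $A=\nabla P$, for a polynomial $P$ of degree at most $2$ with $P(0)=v(0)$. By the Poincar\'e inequality, the mean oscillation of $v-P$ on the ball of radius $r$ is $o(r^2)$. The means of $v-P$ tend to $0$ with $r$, as $v$ is subharmonic. Summing over the radii $2^{-j}r$, we see that the mean of $|v-P|$ is $o(r^2)$.

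Write $P=P_1+P_2$, with $P_1$ affine and $P_2$ homogeneous of degree $2$. The plurisubharmonic functions $v_r(x)=r^{-2}(v-P_1)(rx)$ converge to $P_2$ in $L^1_{loc}$ as $r\to0$. Applying $\ddbar$, we get $T_{ac}(0)=\ddbar P$. By Hartogs' lemma,
$$\limsup_{r\to0}\ \sup_{|x|\leq1}(v_r-P_2)\leq0,$$
which means that $v\leq P+o(|x|^2)$. Proposition \ref{key} now shows that $T_{ac}(0)$ is positive definite. This holds almost everywhere, so $L$ is big by theorem \ref{BP}.
\halmos

\noindent\textbf{Proof of theorem \ref{existence}.}
Since $L$ is not big, $v\equiv-\infty$. In other words, every point leaf over $X^*$ lies in $W$. Given $y_0\in Y$, choose a map $u$ to $Y$, holomorphic near $\overline{\D}$, with $u(0)=y_0$ and $\pi(u(\T))\subset X^*$. A lift of a small disk not contained in $D_2$ will do. The family of disks $\gamma(\zeta,t)=\zeta$, $G(w,t)=u(w)$ has centre $y_0$. Its boundary consists of point leaves over $X^*$, because $Z=0$ if $n\geq2$, and all leaves are point leaves if $n=1$. We conclude by proposition \ref{W}.
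\halmos

\section{Pairs of log-general type}\label{s:big}

We finish with the converse statement. The argument is the usual Ahlfors-Schwarz one, as in \cite{KO}, \cite{CG}, \cite{Vo} and \cite{De}.

\medskip\noindent\textbf{Proof of theorem \ref{main} (ii).}
As $L$ is big, $X$ is Moishezon. So there is a modification $\nu:X'\to X$, with $X'$ smooth and projective, such that $D'=\nu^*D-R_\nu$ has simple normal crossings. The positive part of $D'$ is again reduced. On a suitable desingularization of any log-$K$-correspondence, $g$ lifts to $X'$, and the divisor $R_g-g^*D$ is unchanged. We may therefore replace $(X,D)$ by $(X',D')$.

Write $mL\sim A+D_1+N$, with $m\geq2$, $A$ ample and $N$ effective. Let $\phi_A$ be the weight of a smooth metric on $A$ with curvature $\omega_A>0$. Let $s_j$ be the canonical sections of the components of $D_1$, with smooth norms, and let $s_N$ be that of $N$. The weight
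$$\phi=\frac1m\Big(\phi_A+\log\big|s_N\textstyle\prod_js_j\big|^2\Big)+\epsilon\sum\nolimits_j\|s_j\|^{2/m}$$
on $L$ defines a continuous pseudo-metric $\mu=e^\phi|\omega|^2$ on $L^{-1}$. Outside $\Gamma=D_1\cup D_2\cup N$ it is a smooth volume form. There, for small $\epsilon$, the form $\ddbar\phi$ dominates a positive multiple of
$$\omega_A+\sum\nolimits_j\|s_j\|^{2/m}\,i\,\partial\log\|s_j\|^2\wedge\bar\partial\log\|s_j\|^2.$$
Hence, for some constants $c,c'>0$,
\begin{equation}\label{cone}
(\ddbar\phi)^n\geq c'\,\omega_A^n\prod\nolimits_j\|s_j\|^{2/m-2}\geq c\,\mu.
\end{equation}

We claim that $g^*\mu\leq C\,f^*\kappa_{n,k}$ outside $f^{-1}(\Delta_k)$, with $C=4^nn!/c$, for every log-$K$-correspondence. Base change by the universal covering $\D^n\to\D^n\setminus\Delta_k$ reduces this to the case $k=0$. For $r<1$, let $\kappa^r$ be the Poincar\'e volume form of $r\D^n$. It satisfies $(\ddbar\log\kappa^r)^n=4^nn!\,\kappa^r$. Let $b\not\equiv0$ be a holomorphic function on $\D^n$, with $|b|\leq1$ on $r\D^n$, which vanishes on the proper analytic subset $f(R_f\cup g^{-1}(\Gamma))$. For $\delta>0$, the function
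$$|b\circ f|^\delta\,g^*\mu/f^*\kappa^r$$
is continuous on $f^{-1}(r\D^n)$ by (\ref{ineq}). It tends to $0$ at the boundary because $f$ is proper. So it has a positive maximum, near which it is smooth. At that point $0\leq g^*\ddbar\phi\leq f^*\ddbar\log\kappa^r$. Taking $n$-th powers and using (\ref{cone}), we see that the maximum is at most $C$. Letting $\delta\to0$ and then $r\to1$ proves the claim.

By continuity, the inequality holds at every point where the correspondence is unramified. Therefore $\Phi_{X,D}\geq\mu/C$, which is positive outside $\Gamma$.
\halmos

\end{document}
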